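\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{avg}{Averaging Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\op}{\mathcal L}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\eps}{\varepsilon}
\newcommand{\of}{\overline f}

\begin{document}

\title[Optimal velocity averaging]{Optimal velocity averaging\\ for smooth non-degenerate symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Sobolev regularity of the velocity averages of solutions to $\op(\nabla_x,v)f=\partial_v^Ng$, with $f\in L^p$, $g\in L^q$ and coefficients smooth in $v$. We show that the best exponent in the averaging lemma of Tadmor and Tao holds without their hypothesis on the $v$-derivative of the symbol, and that it is sharp. For transport-diffusion operators we go beyond this exponent when $p>2$. The gain in $W^{s,r}_{loc}$ is then the minimum of four explicit numbers, each of which is necessary. In particular, we find the optimal order of differentiability for every smooth non-degenerate transport operator with a scalar velocity, in every space dimension. We also show that the truncation property cannot be dropped.
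\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

Let $\op(\nabla_x,v)$ be a differential operator of order $\le k$ on $\R^d$, whose coefficients depend smoothly on a velocity $v\in I$. Time, if present, is one of the coordinates of $x$. We ask how much regularity is gained by the averages
\[
\of(x):=\int f(x,v)\phi(v)\,dv,\qquad\phi\in C_0^\infty(I),
\]
of solutions to
\begin{equation}\label{eq}
\op(\nabla_x,v)f=\partial_v^Ng,\qquad f\in L^p,\quad g\in L^q,
\end{equation}
under the non-degeneracy condition\footnote{The constants implied by $\lesssim$ and $\sim$ may depend on $\op$, on the exponents and on fixed cut-offs. They do not depend on the frequency or on the other dyadic parameters.}
\begin{equation}\label{nd}
\big|\{v\in I:\ |\op(i\xi,v)|\le\delta\}\big|\lesssim\Big(\frac{\delta}{|\xi|^\beta}\Big)^{\alpha},\qquad\delta>0,\quad|\xi|\gtrsim1 .
\end{equation}
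Here $\alpha,\beta>0$. The case $N=1$, with $f$ bounded and $g$ a measure, arises in the kinetic formulation of conservation laws and of degenerate parabolic and elliptic equations \cite{LPT,TT}.

Tadmor and Tao \cite{TT} proved an averaging lemma for all symbols with the \emph{truncation property}, which is recalled in Section \ref{ss:trunc}. For a homogeneous symbol, so that $\beta=k$, and for $N=1$ and $p,q\le2$, it gives $\of\in W^{s,r}_{loc}$ with
\begin{equation}\label{tt}
s<k\theta,\qquad\theta=\frac{\alpha/p'}{\alpha(1/q-1/p)+2-\mu},\qquad\frac1r=\frac{1-\theta}p+\frac\theta q .
\end{equation}
The number $\mu$ comes from a second hypothesis,
\begin{equation}\label{link}
|\partial_v\op(i\xi,v)|\lesssim\delta^\mu\quad\text{whenever }|\xi|=1\text{ and }|\op(i\xi,v)|\le\delta .
\end{equation}
The most favorable value is $\mu=1-\alpha$. However, one simple zero of $\op(i\xi,\cdot)$ forces $\mu=0$. As Gess and Lamy \cite{GL} pointed out, this happens already for $\partial_t+v^m\partial_x$.

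In Section \ref{ss:gen} we remove \eqref{link}. The exponent corresponding to $\mu=1-\alpha$ holds for every smooth symbol satisfying \eqref{nd} and the truncation property. The result covers non-homogeneous symbols, all $N$, and any number of velocity variables.

In Section \ref{ss:second} we turn to the transport-diffusion operators
\begin{equation}\label{td}
\op=\ba(v)\cdot\nabla_x-\nabla_x^\top\bb(v)\nabla_x,\qquad\bb=\bb^\top\ge0,\quad v\in I\subset\R,
\end{equation}
with real coefficients, and we let $p,q,r$ vary independently. For $r\le p$, and $q\le p$ if $N=0$, we prove that $\of\in W^{s,r}_{loc}$ whenever
\begin{equation}\label{four}
s<\beta\min\Big\{\frac{1/p'}{N+\frac1\alpha+\frac1q-\frac1p},\ \ \frac{1/2}{N+\frac1\alpha},\ \ \frac{1/r}{N+\beta},\ \ \frac{1/r-1/p}{1/q-1/p}\Big\}.
\end{equation}
The last entry is omitted if $q\ge p$. Here $\alpha\le1$ and $\alpha\beta\le1$, which is automatic when the symbol has a zero with $\xi\ne0$. For transport operators, $1/\alpha$ can be replaced by $d-1$ in the second entry. The precise statements are averaging lemmata \ref{A}, \ref{B} and \ref{C}.

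As an example, take $\op=\partial_t+v\partial_{x_1}+\dots+v^m\partial_{x_m}$, with $N=1$ and $g$ a measure. For $f\in L^2$, \eqref{tt} gives $s<1/(4m+1)$, whereas the true threshold is $1/(2m+3)$. The threshold grows with $p$ until $p=2+1/m$, where it reaches $1/(2m+2)$. It keeps this value even if both $f$ and $g$ are bounded.

Section \ref{s:opt} deals with optimality. For \emph{each} smooth non-degenerate transport operator with a scalar velocity, the first three entries are necessary. This settles the order of differentiability. The fourth entry is necessary when $d(1/q-1/p)\ge1$, so in that case, and also when $q\ge p$, the threshold is determined for every $r\le p$. Over the class \eqref{td}, formula \eqref{four} is optimal for all the above $p,q,r,N$ when $(\alpha,\beta)=(\frac1m,1)$ or $(\frac1{2m},2)$. These are the values which occur for smooth homogeneous symbols having a zero. We also show that the general lemma is false without the truncation property. Section \ref{s:nl} records a consequence for quasilinear equations.

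Three questions are left open. We do not treat the endpoint in $s$. In a fixed dimension with $1/q-1/p$ positive but small, we do not find the threshold for those $r$ for which the fourth entry is the least. Finally, an individual diffusion operator may gain more than \eqref{four}.

\section{The averaging lemmata}

The $L^2$ theory of averaging goes back to Golse, Lions, Perthame and Sentis \cite{GLPS}, and the case $p\ne q$ to DiPerna, Lions and Meyer \cite{DLM}. Optimality for classical transport operators was studied by Lions \cite{Li} and by De Lellis and Westdickenberg \cite{DLW}.

The closest improvement of \cite{TT} is due to Gess and Lamy \cite{GL}, who decompose the velocities according to their distance from the isolated zeros of $\ba'$. For $\partial_t+v^m\partial_x$, with $N=1$ and $q\le p\le2$, their theorem gives the first entry of \eqref{four}. It gives no improvement when $\ba'$ has no zeros, as in the example above. Gess \cite{Ge} obtained optimal results for the porous medium equation by exploiting the structure of its symbol. For fields such as $\ba(v)=v$, it is known that extra integrability of $f$ can compensate for poor integrability of $g$; see Jabin and Vega \cite{JV}, Ars\'enio and Lerner \cite{AL}, and Jabin, Lin and Tadmor \cite{JLT}. For transport with $N=0$ and $p=q=r$, our exponents are dual to those for restricted X-ray transforms, found by Pramanik and Seeger \cite{PS1} and by Ko, Lee and Oh \cite{KLO}.

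We start from the dyadic decomposition of the symbol used in \cite{TT}, and add three steps. First, we decompose according to the length $\ell$ over which the symbol varies in $v$. This length depends on $\xi$. A $v$-derivative costs $1/\ell$, but the velocities concerned have measure at most about $\ell$, and this replaces \eqref{link}. Second, we average over cells of size $\ell$ and interpolate between $f$ and $g$ \emph{before} summing the cells. Third, for large $r$ we sum the cells by decoupling.

Throughout, $I\subset\R^n$ is a bounded open box, and the coefficients of $\op$ are in $C^\infty(\overline I)$. If $n>1$, then $\partial_v^N$ denotes any partial derivative of order $N$. We fix $\phi$ and a closed box $I'\subset I$ whose interior contains $\operatorname{supp}\phi$. The data satisfy
\begin{equation}\label{data}
f\in L^p(I;W^{\sigma,p}),\qquad g\in L^q(I;W^{-\eta,q}),\qquad\sigma,\eta\ge0,
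\end{equation}
where $W^{s,p}$ is the Bessel potential space. If $q=1$ and $\eta=0$, then $g$ may be a finite measure. We write $f_J$ for the Littlewood--Paley piece of $f$ at $|\xi|\sim J$, where $J$ is large and dyadic. We use \eqref{data} through the bounds $\|f_J\|_p\lesssim J^{-\sigma}$ and $\|g_J\|_q\lesssim J^\eta$, the norms being taken in all variables. A symbol and its Fourier multiplier in $x$ are denoted by the same letter.

\subsection{The truncation property and samples of the symbol}\label{ss:trunc}

Following \cite{TT}, we say that $\op$ has the truncation property if the following holds for $1<u<\infty$ and $\psi\in C_0^\infty(\C)$. The multipliers $\psi(\op(i\xi,v)/\delta)$ are bounded on $L^u(\R^d)$ uniformly in $v$ and $\delta>0$, with a bound depending only on the support of $\psi$ and on finitely many of its derivatives. A bump function composed with a linear map is the Fourier transform of a measure whose mass is bounded independently of the map. Hence the operators \eqref{td} have the property: use the map $\xi\mapsto(\ba\cdot\xi/\delta,\bb^{1/2}\xi/\delta^{1/2})$. So do the powers of $\ba\cdot\nabla_x$.

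Assume now that $\op$ has the truncation property. Fix a small $\eps>0$ and an integer $D\ge\max(N,1/\eps)$. For $0<\delta\lesssim J^k$ put $T=2+J^k/\delta$. We write
\[
X\lessapprox X'\quad\text{if}\quad X\le C_\eps(JT)^{C\eps}X',\quad\text{with $C$ independent of $\eps$.}
\]
Other constants may depend on $\eps$. Let $\ell_0$ be the largest power of two below $c_0T^{-1/(D+1)}$, where $c_0>0$ is small. Thus $1/\ell_0\lessapprox1$.

A polynomial of degree $\le D$ on $\R^n$ is determined by its values on the grid $Y=\{0,\dots,D\}^n$. For dyadic $\ell\le\ell_0$ and $v\in I'$, define
\[
z^\ell=(z_y)_{y\in Y},\qquad z_y=\frac{\op(i\xi,v+\ell y)}\delta,\qquad\Theta_\ell(\xi,v)=\Big(\sum_{y\in Y}|z_y-z_0|^2\Big)^{1/2}.
\]
Let $|\xi|\le2J$. On a ball of radius $O(\ell)$, the function $z_0(\xi,\cdot)$ differs from its Taylor polynomial of degree $D$ by $O(\ell^{D+1}T)=O(c_0)$. All norms on polynomials of degree $\le D$ modulo constants are equivalent. Therefore, for $|v-v'|\lesssim\ell$ and $\ell'\sim\ell$,
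\begin{equation}\label{comp}
\Theta_{\ell'}(\xi,v')+|z_0(\xi,v')-z_0(\xi,v)|\lesssim\Theta_\ell(\xi,v)+c_0,
\end{equation}
with a constant independent of $c_0$.

\begin{lemma}\label{l:mult}
Let $\chi\in C_0^\infty(\R^d)$, $\psi\in C_0^\infty(\C)$ and $\Psi\in C_0^\infty(\C^Y)$. The symbols
\[
\chi(\xi/J)\psi(z_0)\qquad\text{and}\qquad\chi(\xi/J)(\ell\partial_v)^j\big[\Psi(z^\ell)\big],\quad0\le j\le N,
\]
have kernels of $L^1$ norm $\lessapprox1$, uniformly in $v\in I'$.
\end{lemma}

\begin{proof}
Let $K$ be the kernel of $\chi(\xi)\psi(\op(iJ\xi,v)/\delta)$. The truncation property gives $\|K\|_u\lesssim1$ for each $1<u<\infty$. Integration by parts gives $|K(x)|\lesssim(T/|x|)^{d+1}$. Use H\"older's inequality on $|x|\le T^{d+1}$ and the pointwise bound elsewhere. This yields $\|K\|_1\lesssim T^{d(d+1)/u'}$, an arbitrarily small power of $T$.

Next, as in \cite[\S2.4]{TT}, expand $\Psi$ in a Fourier series. It becomes a sum of products $\prod_y\psi_y(z_y)$ of modulated bump functions. The coefficients decay rapidly, while the derivatives of the factors grow polynomially. This proves the case $j=0$.

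For $1\le j\le D$, Taylor's formula for the coefficients of $\op$ gives
\[
(\ell\partial_v)^jz_y=\sum_{y'\in Y}c_{y'}z_{y'}+P(\xi).
\]
Here the $c_{y'}$ are constants, and $P$ is a polynomial of degree $\le k$ with coefficients $O(\ell^{D+1}/\delta)=O(J^{-k})$. By the chain rule, $(\ell\partial_v)^j[\Psi(z^\ell)]$ is a finite sum of bump functions of $z^\ell$, each multiplied by a product of such polynomials and their conjugates. Cut off to $|\xi|\lesssim J$, these polynomials have kernels bounded in $L^1$.
\end{proof}

For $C\ge2$, let $E_C(\delta,\ell)$ be the set of $(\xi,v)\in\R^d\times I'$ such that
\[
J/C\le|\xi|\le CJ,\qquad|z_0|\le C,\qquad\text{and, if }\ell<\ell_0,\quad1/C\le\Theta_\ell\le C .
\]

\begin{lemma}\label{l:meas}
For every $\xi$ we have $|\{v:(\xi,v)\in E_C(\delta,\ell)\}|\lesssim\ell/\ell_0\lessapprox\ell$.
\end{lemma}

\begin{proof}
Cover $I'$ by $O(\ell_1^{-n})$ cubes of side $\ell_1=c\ell_0$. We may assume $\ell<\ell_1$. If $c=c(C)$ is small, then on each cube, enlarged to contain the sample points, $z_0(\xi,\cdot)$ is within $1/(4C|Y|)$ of a polynomial $P$ of degree $\le D$. At a point $v$ of our set we thus have $|P(v)|\le2C$ and
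\[
|P(v+\ell y)-P(v)|\ge1/(2C|Y|)\quad\text{for some }y\in Y .
\]
Factoring the non-constant polynomial $\tau\mapsto P(v+\tau y)$, we see that it has a complex root of modulus $O(\ell)$. Hence the points $v$ associated with a given $y$ meet each line parallel to $y$ in a set of length $O(\ell)$. Each cube therefore contributes $O(\ell\,\ell_1^{n-1})$.
\end{proof}

We call $h(x,v)$ \emph{adapted to $(\delta,\ell)$} if its Fourier transform in $x$ is supported in $E_C(\delta,\ell)$, with $C$ independent of $J,\delta,\ell$. Lemma \ref{l:mult} provides a bounded symbol $\Pi(\xi,v)$, supported in $E_{2C}(\delta,\ell)$, such that $\Pi h=h$ for all such $h$. Its kernel has $L^1$ norm $\lessapprox1$.

The operator $h\mapsto\int\Pi h\,dv$ thus has norm $\lessapprox1$ on $L^1$ and on $L^\infty$. On $L^2$ we estimate it by Plancherel's theorem and Cauchy--Schwarz in $v$, using Lemma \ref{l:meas} and \eqref{nd}. Interpolation gives, for adapted $h$,
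\begin{equation}\label{basic}
\Big\|\int h\,dv\Big\|_r\lessapprox\min\big\{\ell,(\delta/J^\beta)^\alpha\big\}^{\min(1/r,1/r')}\|h\|_r .
\end{equation}

\subsection{Averages over velocity cells}

Let $\psi_0\in C_0^\infty(\C)$ equal $1$ for $|z|\le1$ and $0$ for $|z|\ge2$. Put $\psi(z)=\psi_0(z)-\psi_0(2z)$ and $F_\delta=\int\phi\,\psi(\op/\delta)f_J\,dv$. For each dyadic $\delta_0$,
\begin{equation}\label{split}
\of_J=\int\phi\,\psi_0(\op/\delta_0)f_J\,dv+\sum_{\delta_0<\delta\lesssim J^k}F_\delta\qquad(\delta\text{ dyadic}).
\end{equation}
In the next lemma we allow an error term $e$, which will later come from localization.

\begin{lemma}\label{l:dec}
Suppose that $\op f=\partial_v^Ng+e$. Then $F_\delta=\sum_\ell\int h_\ell\,dv$, where the sum has $O(\log T)$ terms. Each $h_\ell$ is a sum $h_\ell'+h_\ell''$ of functions adapted to $(\delta,\ell)$, and for $1\le p,q\le\infty$,
\[
\|h_\ell\|_p\lessapprox\|f_J\|_p,\qquad\|h_\ell'\|_q\lessapprox\frac{\|g_J\|_q}{\delta\ell^N},\qquad\|h_\ell''\|_p\lessapprox\frac1\delta\Big\|\psi_0\Big(\frac{\op}{2\delta}\Big)e_J\Big\|_p .
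\]
\end{lemma}

\begin{proof}
Set
\[
\mathfrak m_{\ell_0}=\psi(z_0)\psi_0(\Theta_{\ell_0}),\qquad\mathfrak m_\ell=\psi(z_0)\big(\psi_0(\Theta_\ell)-\psi_0(\Theta_{2\ell})\big)\quad(\ell<\ell_0).
\]
For $|\xi|\le2J$ we have $\Theta_\ell\lesssim\ell T$. So only $O(\log T)$ of these symbols are non-zero there, and they add up to $\psi(z_0)$. Both $\mathfrak m_\ell$ and $\mathfrak m_\ell/z_0$ are differences of bump functions of $z^\ell$ and of $z^{2\ell}$ (a single bump function if $\ell=\ell_0$). Hence Lemma \ref{l:mult} applies to them.

Tile $\R^n$ by cubes $Q$ of side $\ell$. Write $\phi=\sum\phi_Q$, with $\phi_Q$ supported in $2Q$ and $|\partial_v^j\phi_Q|\lesssim\ell^{-j}$. Define
\[
h_\ell(\cdot,v)=\frac1{|Q|}\int\phi_Q(w)\,\mathfrak m_\ell(\cdot,w)f_J(\cdot,w)\,dw,\qquad v\in Q .
\]
Then $\sum_\ell\int h_\ell\,dv=F_\delta$. Since $\mathfrak m_\ell=\delta^{-1}(\mathfrak m_\ell/z_0)\op$, the equation gives $h_\ell=h_\ell'+h_\ell''$, where on $Q$
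\[
h_\ell'=\frac{(-1)^N}{\delta|Q|}\int\partial_w^N\Big[\phi_Q\frac{\mathfrak m_\ell}{z_0}\Big]g_J\,dw,\qquad h_\ell''=\frac1{\delta|Q|}\int\phi_Q\frac{\mathfrak m_\ell}{z_0}\,\psi_0\Big(\frac\op{2\delta}\Big)e_J\,dw .
\]
The three bounds follow from Lemma \ref{l:mult}, H\"older's inequality on $2Q$, and the bounded overlap of the cubes $2Q$.

It remains to check the supports. If $\mathfrak m_\ell(\xi,w)\ne0$ and $\ell<\ell_0$, then at $(\xi,w)$
\[
|z_0|\le2,\qquad\min(\Theta_\ell,\Theta_{2\ell})\le2,\qquad\max(\Theta_\ell,\Theta_{2\ell})\ge1 .
\]
For $w\in2Q$ and $v\in Q$, \eqref{comp} then gives $|z_0(\xi,v)|\lesssim1$ and $\Theta_\ell(\xi,v)\sim1$, provided $c_0$ is small. For $\ell=\ell_0$ only the bound on $z_0$ is needed, and it follows in the same way.
\end{proof}

\subsection{General symbols}\label{ss:gen}

\begin{avg}\label{A}
Let $\op$ satisfy \eqref{nd} and the truncation property. Let $1<p<\infty$, $1\le q\le\infty$, $0<\theta<1$ and $1/r=(1-\theta)/p+\theta/q$, and assume that
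\begin{equation}\label{condA}
\theta\Big(N+\frac1\alpha\Big)\le\min\Big(\frac1r,\frac1{r'}\Big).
\end{equation}
If $f,g$ satisfy \eqref{data} and $\op f=\partial_v^Ng$ on $\R^d\times I$, then
\[
\of\in W^{s,r}_{loc}(\R^d)\qquad\text{for all }s<(1-\theta)\sigma+\theta(\beta-\eta).
\]
If the inequality \eqref{condA} is strict, then for every $\eps>0$,
\begin{equation}\label{multi}
\|\of_J\|_r\le C_\eps J^{\eps-\theta\beta}\|f_J\|_p^{1-\theta}\|g_J\|_q^\theta .
\end{equation}
\end{avg}

\begin{rem}
For $p,q\le2$ and $N=1$, equality in \eqref{condA} gives the value of $\theta$ in \eqref{tt} with $\mu=1-\alpha$. When $n=1$ and the symbol has a zero $(\xi,v_0)$, no larger $\mu$ can occur. Indeed, \eqref{link} with $\mu<1$ implies $|\op(i\xi,v)|\lesssim|v-v_0|^{1/(1-\mu)}$, and then \eqref{nd} forces $\alpha\le1-\mu$.
\end{rem}

\begin{proof}
Suppose first that $\min(1/r,1/r')=N\theta+\theta/\alpha+\tau$ with $\tau>0$. Apply Lemma \ref{l:dec} with $e=0$, so that $h_\ell=h_\ell'$. By H\"older's inequality,
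\[
\|h_\ell\|_r\lessapprox(\delta\ell^N)^{-\theta}\|f_J\|_p^{1-\theta}\|g_J\|_q^\theta .
\]
The factor in \eqref{basic} is at most $\ell^{N\theta}(\delta/J^\beta)^\theta\min(1,\delta/J^\beta)^{\alpha\tau}$. Hence
\[
\|F_\delta\|_r\lessapprox J^{-\theta\beta}\min(1,\delta/J^\beta)^{\alpha\tau}\|f_J\|_p^{1-\theta}\|g_J\|_q^\theta .
\]
For small $\eps$, these bounds are summable over all dyadic $\delta\lesssim J^k$, at the cost of a factor $J^{C\eps}$. The first integrand in \eqref{split} is adapted to $(\delta_0,\ell_0)$. By \eqref{basic}, its integral tends to zero in $L^p$ as $\delta_0\to0$. This proves \eqref{multi}.

In the case of equality, apply \eqref{multi} with $\theta_1<\theta$ and the corresponding $r_1$. Condition \eqref{condA} is then strict, because its right side is concave in $\theta$ and positive at $\theta=0$. Pass from $L^{r_1}$ to $L^r_{loc}$ by H\"older's or Bernstein's inequality, and let $\theta_1\uparrow\theta$.
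\end{proof}

\subsection{A decoupling estimate}

For the rest of this section $n=1$. We use the following theorem of Bourgain, Demeter and Guth \cite{BDG}, in the form given in \cite[\S1 and \S3.3]{GLYZ}. Let $\Gamma(y)=(y,\dots,y^j)$. Let $R$ be a power of two, and let $y_1,\dots,y_R$ be the midpoints of the partition of $[0,1]$ into $R$ equal intervals. Suppose that $F_i$ has spectrum in the box
\[
\mathcal U_i=\Big\{\Gamma(y_i)+\sum_{l=1}^j\tau_l\Gamma^{(l)}(y_i):\ |\tau_l|\le CR^{-l}\Big\}.
\]
Then $\|\sum F_i\|_{j(j+1)}\le C_\eps R^\eps(\sum\|F_i\|_{j(j+1)}^2)^{1/2}$.

Smooth projections onto these boxes have kernels bounded in $L^1$. So we may interpolate with orthogonality in $L^2$ and with the triangle inequality in $L^\infty$. Since $j(j+1)/2\ge j$, we get for $2\le u<\infty$
\begin{equation}\label{bdg}
\Big\|\frac1R\sum F_i\Big\|_u\le C_\eps R^{\eps-\min(1/2,\,j/u)}\Big(\frac1R\sum\|F_i\|_u^u\Big)^{1/u}.
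\end{equation}
The same holds on $\R^d$ for spectra in $\pi^{-1}\mathcal U_i$, uniformly over linear maps $\pi:\R^d\to\R^j$. To see this, apply \eqref{bdg} to $x'\mapsto W(x')F_i(x+\pi^\top x')$, where $W$ is a Schwartz function with spectrum in the ball of radius $R^{-j}$. Then integrate the $u$-th powers in $x$.

The next proposition is a matrix-valued counterpart of the estimates in \cite{PS1,KLO}. The idea of iterating a model decoupling inequality through the scales is due to Pramanik and Seeger \cite{PS2}. What we need in addition is uniformity in $M$, since transport and diffusion scale differently.

\begin{prop}\label{p:K}
Let $M(v)$ be a real $L\times d$ matrix polynomial of degree $\le D$. Let $V$ be an interval, $\Xi\subset\R^d$ a compact set, and $\gamma\ge1$, $\lambda>0$, $H\ge2$. Assume that for all $\xi\in\Xi$ and all intervals $V'\subset V$,
\begin{equation}\label{type}
\lambda\big(|V'|/|V|\big)^\gamma\le1+\sup_{v\in V'}|M(v)\xi|\le H .
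\end{equation}
If $h(\cdot,v)$ has spectrum in $\{\xi\in\Xi:|M(v)\xi|\le1\}$, then for $u=2\gamma$ and every $\eps>0$,
\[
\Big\|\frac1{|V|}\int_Vh\,dv\Big\|_u\le C_{\eps,\gamma,D,L}\,H^\eps\lambda^{-1/u}\Big(\frac1{|V|}\int_V\|h(\cdot,v)\|_u^u\,dv\Big)^{1/u}.
\]
\end{prop}

\begin{proof}
We may take $V=[0,1]$. Let $R\ge2$ be a power of two with $R\sim H^{\eps_1}$, where $\eps_1$ is small in terms of $\eps,D,L$.

\emph{Step 1: freezing the Taylor coefficients.} Put $c_l(\xi,v)=M^{(l)}(v)\xi/l!$, so that $|c_l(\xi,v)|\lesssim H$ on $\Xi$. Take a smooth partition of unity on $\{c\in\R^L:|c|\lesssim H\}$, made of $O(R^{DL}\log H)$ bump functions adapted to balls $B(c,R^{-D}(1+|c|))$. Compose it with each of the linear maps $c_l(\cdot,v)$, $1\le l\le D$. This splits $h$ into $O(H^\eps)$ pieces, each of norm $\lesssim\|h\|_u$. We may therefore assume that there are fixed vectors $c_1,\dots,c_D$ such that
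\begin{equation}\label{freeze}
|c_l(\xi,v)-c_l|\le R^{-D}(1+|c_l|)
\end{equation}
whenever $\xi$ is in the spectrum of $h(\cdot,v)$. Define
\[
K(w)=\max\big(1,|c_1|w,\dots,|c_D|w^D\big),\qquad0<w\le1 .
\]
On the spectrum we have
\begin{equation}\label{coef}
|c_l(\xi,v)|w^l\le3K(w),\qquad0\le l\le D,\quad0<w\le1 .
\end{equation}
Unless $h=0$, it follows from \eqref{type} that $K(w)\gtrsim\lambda w^\gamma$. The slope $\kappa(w)=wK'(w)/K(w)$ is a non-decreasing step function with values in $\{0,\dots,D\}$. It vanishes for $w\ll1/H$.

\emph{Step 2: one scale.} For $w=R^{-i}$, let $\mathcal N(w)^u$ be the mean of $\|w^{-1}\int_{V'}h\,dv\|_u^u$ over the intervals $V'$ of length $w$ which tile $[0,1]$. By Minkowski's and H\"older's inequalities,
\begin{equation}\label{triv}
\mathcal N(w)\le\mathcal N(w/R)\le\|h\|_u .
\end{equation}
Call $w$ \emph{good} if $R^Dw\le1$ and $\kappa$ equals a constant $j\ge1$ on $(w/R,R^Dw)$. We claim that then
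\begin{equation}\label{step}
\mathcal N(w)\le C_\eps R^{\eps-\min(1/2,\,j/u)}\mathcal N(w/R).
\end{equation}
Indeed, $K(w')=|c_j|w'^j$ for $w/R\le w'\le R^Dw$, and in particular $|c_j|\ge1$. Fix $V'=[v_0,v_0+w]$ and consider the scalar polynomial
\[
P_\xi(y)=\frac{c_j\cdot M(v_0+wy)\xi}{|c_j|^2w^j}.
\]
Let $\xi$ be in the spectrum of $h(\cdot,v_0+wy')$, and write $P_\xi(y)=\sum_lp_l(y-y')^l$. Using \eqref{coef} at $w/R$, then \eqref{freeze}, and then \eqref{coef} at $R^Dw$, we obtain
\[
|p_l|\le3R^{l-j}\ \ (l<j),\qquad|p_j-1|\le2R^{-D},\qquad|p_l|\le3R^{-D}\ \ (l>j).
\]
Let $\pi\xi$ be the part of $P_\xi$ of degree $<j$ in $y$. It depends linearly on $\xi$. If $|y'-y_i|\le1/R$, then re-expanding about $y_i$ gives
\[
\pi\xi=\big[(y-y_i)^j-y^j\big]+\sum_{l<j}O(R^{l-j})(y-y_i)^l .
\]
In suitable linear coordinates on the polynomials of degree $<j$, the curve $y'\mapsto(y-y')^j-y^j$ is $\Gamma(y')$. Its derivative of order $j-l$ is a non-zero multiple of $(y-y')^l$. Hence $\pi\xi\in\mathcal U_i$. So \eqref{bdg} applies to the averages of $h$ over the $R$ subintervals of $V'$, and \eqref{step} follows.

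\emph{Step 3: iteration.} Let $i_0$ be the first index with $K(R^{-i_0})=1$. Then $R^{i_0}\lesssim RH$, so $i_0=O_{\eps_1}(1)$. Since $\kappa$ has at most $D$ jumps, all but $O(D^2)$ of the scales $R^{-i}$, $0\le i<i_0$, are good. At the other scales we use \eqref{triv}, which loses at most $R^{1/2}$ each time. Therefore
\[
\mathcal N(1)\lesssim H^{C\eps}\exp\Big(-\int_0^1\min\Big(\frac12,\frac{\kappa(w)}u\Big)\frac{dw}w\Big)\|h\|_u .
\]
Choose $w_*\in(0,1]$ so that $\kappa<\gamma$ on $(0,w_*)$ and $\kappa\ge\gamma$ on $(w_*,1)$. Since $u=2\gamma$, the exponential equals
\[
w_*^{1/2}K(w_*)^{-1/u}\lesssim w_*^{1/2}(\lambda w_*^\gamma)^{-1/u}=\lambda^{-1/u}.\qedhere
\]
\end{proof}

\subsection{First and second order symbols}\label{ss:second}

We now take $\op$ of the form \eqref{td}. The results are local: the equation holds on $\mathcal O\times I$, where $\mathcal O\subset\R^d$ is open, and \eqref{data} holds locally in $x$. The exponents satisfy
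\begin{equation}\label{range}
\begin{gathered}
1<p\le\infty,\qquad1\le q\le\infty,\qquad1\le r\le p,\qquad r<\infty,\\
q\le p\ \text{ if }N=0,\qquad\nu:=\beta-\sigma-\eta>0 .
\end{gathered}
\end{equation}
Given $m_1$ and $m_2$, let $\theta_*(m_1,m_2)$ be the minimum of
\begin{equation}\label{thetas}
\theta_1=\frac{1/p'}{N+m_1+\frac1q-\frac1p},\quad\theta_2=\frac{1/2}{N+m_2},\quad\theta_3=\frac{1/r}{N+\beta},\quad\theta_4=\frac{1/r-1/p}{1/q-1/p},
\end{equation}
where $\theta_4$ is omitted if $q\ge p$.

\begin{avg}\label{B}
Let the operator \eqref{td} satisfy \eqref{nd} with $\alpha\le1$ and $\alpha\beta\le1$. Assume \eqref{range}. If $f,g$ satisfy \eqref{data} locally in $\mathcal O$, and $\op f=\partial_v^Ng$, then
\[
\of\in W^{s,r}_{loc}(\mathcal O)\qquad\text{for all }s<\sigma+\nu\,\theta_*(1/\alpha,1/\alpha).
\]
\end{avg}

The restrictions on $\alpha$ and $\beta$ follow from \eqref{nd} if $\op(i\xi_0,v_0)=0$ for some $\xi_0\ne0$ and $v_0\in I$. Indeed, since $\bb\ge0$, we then have $|\op(iJ\xi_0,v)|\lesssim J|v-v_0|+J^2|v-v_0|^2$.

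For transport operators more is true. Let $d\ge2$. We say that $\ba:I\to\R^d$ has \emph{type $m$} if $m<\infty$ is the largest order of a zero in $I$ of the functions $\ba(\cdot)\cdot\xi$, $\xi\ne0$. Necessarily $m\ge d-1$. On compact subintervals, finite type is equivalent to non-degeneracy, and the best exponent is the reciprocal of the type; compare \cite{Ju}.

\begin{avg}\label{C}
Let $\ba$ have type $m$. Let $\op=\ba\cdot\nabla_x$ and $k=1$, or $\op=-(\ba\cdot\nabla_x)^2$ and $k=2$. Assume \eqref{range} with $\beta=k$. Then the conclusion of averaging lemma \ref{B} holds for all
\[
s<\sigma+\nu\,\theta_*\big(km,k(d-1)\big).
\]
\end{avg}

Both results rest on the following improvement of \eqref{basic}.

\begin{lemma}\label{l:gain}
Let $\op$ be as in \eqref{td} and let $\alpha\beta\le1$. Suppose that an interval $V\subset I$ and a number $A$ satisfy
\begin{equation}\label{ndV}
|\{v\in V:|\op(i\xi,v)|\le\delta\}|\le A|V|\big(\delta/|\xi|^\beta\big)^\alpha\qquad\text{for all }\delta\ge1,\ \xi\ne0 .
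\end{equation}
Let $\theta>0$ and $1\le r\le t\le\infty$ satisfy
\[
\theta(N+1/\alpha)\le\min(1/2,1/t'),\qquad\theta(N+\beta)\le1/r .
\]
If $\delta\ge1$ and $h$ is adapted to $(\delta,\ell)$, then on any fixed ball $B$, uniformly in $V$ and $A$,
\[
\Big\|\int_Vh\,dv\Big\|_{L^r(B)}\lessapprox|V|^{1/t'-N\theta}A^{\theta/\alpha}\Big(\frac{\delta\ell^N}{J^\beta}\Big)^\theta\|h\|_t .
\]
\end{lemma}

\begin{proof}
Put $\omega=A(\delta/J^\beta)^\alpha$ and $\gamma=1/(\alpha\beta)\ge1$. Let $\mathcal A_u$ be the norm of $h\mapsto|V|^{-1}\int_V\Pi h\,dv$, from $L^u(dx\,dv/|V|)$ to $L^u(dx)$. As in \eqref{basic},
\begin{equation}\label{three}
\mathcal A_u\lessapprox1\ \ (1\le u\le\infty),\qquad\mathcal A_2\lessapprox(\ell/|V|)^{1/2},\qquad\mathcal A_2\lesssim\omega^{1/2}.
\end{equation}

We claim that also $\mathcal A_{2\gamma}\lessapprox\omega^{1/2}$. Divide $V$ into $\lceil J^\eps\rceil$ equal intervals. It suffices to treat one of them, $V_1$, containing a point $v_1\in I'$. Fix an odd integer $D_1\ge3/\eps$. Let $\tilde\ba$ be the Taylor polynomial of $\ba$ at $v_1$ of degree $D_1$. Let $\tilde\bb$ be that of $\bb$, plus $C(v-v_1)^{D_1+1}\mathrm{Id}$.

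Near $I'$, the matrix $\bb$ agrees with a non-negative matrix function in $C_0^\infty(\R)$. By Taylor's theorem, $\tilde\bb\ge0$ on all of $\R$ if $C$ is large. A real symmetric $d\times d$ matrix polynomial which is non-negative on $\R$ factors as $\Sigma^\top\Sigma$, with $\Sigma$ a real $2d\times d$ matrix polynomial of half the degree. This is the matrix Fej\'er--Riesz theorem; see \cite{CLR}. Write $\tilde\bb=\Sigma^\top\Sigma$ and set
\[
M(v)\xi=c\,\big(\tilde\ba(v)\cdot\xi/\delta,\ \Sigma(v)\xi/\delta^{1/2}\big).
\]
For $v\in V_1$ and $|\xi|\sim J$, replacing $(\ba,\bb)$ by $(\tilde\ba,\tilde\bb)$ changes the symbol by $O(1)$. So if $c$ is small, $|M(v)\xi|\le1$ on the support of $\Pi$.

Conversely, let $V'\subset V_1$ and $K=1+\sup_{V'}|M\xi|$. On $V'$ we have $|\ba\cdot\xi|\lesssim K\delta$ and $\langle\bb\xi,\xi\rangle\lesssim K^2\delta$, that is, $|\op(i\xi/K,v)|\lesssim\delta$. Now \eqref{ndV} gives $|V'|/|V|\lesssim\omega K^{1/\gamma}$. Thus \eqref{type} holds on $V_1$ for $|\xi|\sim J$, with $\lambda\sim(J^\eps\omega)^{-\gamma}$ and $H\sim J$. Proposition \ref{p:K} proves the claim.

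By interpolation, $\mathcal A_u\lessapprox\omega^{1/2}$ for $2\le u\le2\gamma$. Interpolate again, giving this bound the weight $2\theta/\alpha$, the second bound in \eqref{three} the weight $2N\theta$, and the first bound the remaining weight. We obtain
\begin{equation}\label{Au}
\mathcal A_u\lessapprox(\ell/|V|)^{N\theta}\omega^{\theta/\alpha}\qquad\text{for}\quad\theta(N+\beta)\le\frac1u\le1-\theta\Big(N+\frac1\alpha\Big).
\end{equation}
By the hypotheses, this range contains some $u\in[r,t]$.

Finally, take a Schwartz function $W$ with $|W|\ge1$ on $B$ and with spectrum in a small fixed ball. For $|\xi'|\le1$, the positivity of $\bb$ gives
\[
|\op(i(\xi+\xi'),v)-\op(i\xi,v)|\lesssim|\xi'|\big(1+|\op(i\xi,v)|^{1/2}\big).
\]
Since $\delta\ge1$, the function $Wh$ is still adapted, with $2C$ in place of $C$. H\"older's inequality gives $\|Wh\|_{L^u(dx\,dv/|V|)}\lesssim|V|^{-1/t}\|h\|_t$. Applying \eqref{Au} to $Wh$ completes the proof.
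\end{proof}

\begin{proof}[Proof of averaging lemma \ref{B}]
There is nothing to prove if $\theta_*=0$. Otherwise, let $0<\theta<\theta_*$ and $1/t=(1-\theta)/p+\theta/q$. By \eqref{range} and \eqref{thetas},
\begin{equation}\label{conds}
\theta\Big(N+\frac1\alpha\Big)<\min\Big(\frac12,\frac1{t'}\Big),\quad\theta(N+\beta)<\frac1r,\quad r\le t,\quad\frac\theta\alpha<\frac1{p'},\quad\theta<\frac12 .
\end{equation}
The fourth inequality uses $N+1/q-1/p\ge0$. Also, \eqref{ndV} holds with $V=I$ and $A\sim1$.

Let $\zeta\in C_0^\infty(\mathcal O)$, supported in a ball $B$. Then $\op(\zeta f)=\partial_v^N(\zeta g)+e$, where
\[
e=\big(\ba\cdot\nabla\zeta+\operatorname{tr}(\bb\nabla^2\zeta)\big)f-2\nabla_x\cdot(\bb f\nabla\zeta).
\]
The symbol $\psi_0(\op/2\delta)\,\bb^{1/2}\xi/\delta^{1/2}$ is a fixed bump function composed with a linear map. Hence, for $\delta\ge1$,
\[
\|\psi_0(\op/2\delta)e_J\|_p\lesssim\delta^{1/2}J^{-\sigma}.
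\]
Apply \eqref{split}, with $\delta_0=1$, and Lemma \ref{l:dec} to $\zeta f$. There are $O(\log^2J)$ terms. We have $\|h_\ell''\|_p\lessapprox\delta^{-1/2}J^{-\sigma}$, hence $\|h_\ell'\|_p\lessapprox J^{-\sigma}$, and so by H\"older's inequality
\[
\|h_\ell'\|_t\lessapprox J^{-(1-\theta)\sigma+\theta\eta}(\delta\ell^N)^{-\theta}.
\]
Lemma \ref{l:gain} gives $\|\int h_\ell'\,dv\|_{L^r(B)}\lessapprox J^{-\sigma-\theta\nu}$. The same lemma, with $(N,t)$ replaced by $(0,p)$, gives
\[
\Big\|\int h_\ell''\,dv\Big\|_{L^r(B)}\lessapprox(\delta/J^\beta)^\theta\delta^{-1/2}J^{-\sigma}\le J^{-\sigma-\theta\beta}.
\]
The first integrand in \eqref{split} is adapted to $(1,\ell_0)$, and is estimated in the same way as $h_\ell''$. Since $\nu\le\beta$, we conclude that $\|(\zeta\of)_J\|_{L^r(B)}\lesssim J^{C\eps-\sigma-\theta\nu}$. Now let $\eps\downarrow0$ and $\theta\uparrow\theta_*$.
\end{proof}

\begin{proof}[Proof of averaging lemma \ref{C}]
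Fix $v_0\in I'$. By Gaussian elimination there is a basis $e_1,\dots,e_d$ of $\R^d$ such that
\begin{equation}\label{normal}
\ba(v)\cdot e_j=(v-v_0)^{k_j}\big(1+O(v-v_0)\big),\qquad0\le k_1<\dots<k_d\le m .
\end{equation}
As $w\to0$, the functions $w^{-k_j}\ba(v_0+wy)\cdot e_j$ converge smoothly to $y^{k_j}$ on $1\le|y|\le2$. The Wronskian of these monomials does not vanish there.

For $\xi=\sum\xi_je_j\ne0$, put $X=\max_jw^{k_j}|\xi_j|\gtrsim w^m|\xi|$. For small $w$, the function $y\mapsto\ba(v_0+wy)\cdot\xi/X$ is bounded in $C^d$. At each point, one of its derivatives of order $0,\dots,d-1$ is bounded below in modulus. By the standard sublevel set estimate, it has modulus $\le\tau$ on a set of measure $O(\tau^{1/(d-1)})$. Thus \eqref{ndV} holds on the intervals $V=\{w\le\pm(v-v_0)\le2w\}$, with
\[
\alpha=\frac1{k(d-1)},\qquad\beta=k,\qquad A\sim w^{-m/(d-1)} .
\]

Let $0<\theta<\theta_*(km,k(d-1))$ and define $t$ as before. Then \eqref{conds} holds for this $\alpha$. The prefactor in Lemma \ref{l:gain} is $w^{1/t'-\theta(N+km)}$, or $w^{1/p'-\theta km}$ when $(N,t)$ is replaced by $(0,p)$. Both exponents are positive because $\theta<\theta_1$. So we can sum over small dyadic $w$, and then over finitely many neighborhoods covering $I'$. This gives the two bounds for $\int h\,dv$ used in the previous proof, and the rest of that proof is unchanged.
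\end{proof}

\section{Optimality}\label{s:opt}

\subsection{The four obstructions}

\begin{thm}\label{t:opt}
In the setting of averaging lemma \ref{C}, there is $\phi\in C_0^\infty(I)$ with the following property. Suppose that $\of\in W^{s,r}_{loc}(\R^d)$ for every solution on $\R^d\times I$ which satisfies \eqref{data} locally. Then, with $m_1=km$ and $m_2=k(d-1)$ in \eqref{thetas},
\[
s\le\sigma+\nu\min(\theta_1,\theta_2,\theta_3).
\]
If $d(1/q-1/p)\ge\nu$, then also $s\le\sigma+\nu\theta_4$.
\end{thm}

\begin{proof}
Let $v_0$ be a point where a zero of order $m$ occurs, and take $\phi\ge0$ equal to $1$ near $v_0$. By \eqref{normal}, there is a closed interval $I_1$ near $v_0$ on which the Wronskian of $\ba$ does not vanish, $\ba\cdot e_1\ne0$, and $y(v)=(\ba\cdot e_2)/(\ba\cdot e_1)$ has non-zero derivative.

The solutions $(f,g)$ form a Fr\'echet space, so the closed graph theorem turns the hypothesis into an a priori estimate. Our examples have spectrum in $|\xi|\sim J$ and are bounded by a power of $J$. For them the estimate reads
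\begin{equation}\label{apriori}
J^s\|\of\|_{L^r(B)}\lesssim J^\sigma\|f\|_{L^p(B'\times I)}+J^{-\eta}\|g\|_{L^q(B'\times I)}+O(J^{-\infty}),
\end{equation}
where $B$ is the unit ball and $B'$ is a fixed ball. Complex solutions are allowed, since $\op$ has real coefficients.

\emph{The building block.} Let $|\xi|\sim J$. Suppose that $\op(i\xi,\cdot)$ has a zero of order $j\ge1$ at $v_1$, with $|\partial_v^j\op(i\xi,v_1)|\sim J^k$, and that $\phi=1$ near $v_1$. Take a non-zero $\varphi\in C_0^\infty(1,2)$ with $\varphi\ge0$. For small $\ell$, set
\[
g=c\,J^k\ell^{j+N}\varphi\Big(\frac{v-v_1}\ell\Big)e^{ix\cdot\xi},\qquad f=\frac{\partial_v^Ng}{\op(i\xi,v)} .
\]
Integration by parts shows that $\int\varphi^{(N)}(\tau)\tau^{-j}d\tau\ne0$. By Taylor expansion of the symbol, we can therefore choose $|c|\sim1$ so that
\[
\of=\ell e^{ix\cdot\xi},\qquad|f|\lesssim1,\qquad|g|\lesssim J^k\ell^{j+N}.
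\]
Both $f$ and $g$ are supported in $\ell<v-v_1<2\ell$.

(i) \emph{One block.} Take $v_1=v_0$ and $j=km$. Then \eqref{apriori} gives
\[
J^s\ell\lesssim J^\sigma\ell^{1/p}+J^{k-\eta}\ell^{km+N+1/q}.
\]
The choice $\ell^{N+km+1/q-1/p}=J^{-\nu}$ yields $s\le\sigma+\nu\theta_1$.

(ii) \emph{Blocks with random signs.} Take $\sim1/\ell$ points $v_i\in I_1$, spaced $3\ell$ apart. Let $\xi_i$ have length $J$ and be orthogonal to $\ba(v_i),\dots,\ba^{(d-2)}(v_i)$. Then $j=k(d-1)$, and the blocks have disjoint supports in $v$. By Khintchine's inequality, some signed sum of them has $\|\of\|_{L^1(B)}\gtrsim\ell^{1/2}$. Thus
\[
J^s\ell^{1/2}\lesssim J^\sigma+J^{k-\eta}\ell^{k(d-1)+N}.
\]
The choice $\ell^{N+k(d-1)}=J^{-\nu}$ yields $s\le\sigma+\nu\theta_2$.

(iii) \emph{Coherent blocks.} Take $\sim1/\ell$ points $v_i\in I_1$ such that the $y(v_i)$ form an arithmetic progression of step $C\ell$, with $C$ large. Put $\xi_i=J(e_2-y(v_i)e_1)$, so that $j=k$, and add the blocks. Then $|\of|$ is a normalized Dirichlet kernel. It is $\gtrsim1$ when $CJ\ell\,x\cdot e_1$ lies within $c\ell$ of $2\pi\mathbb Z$, and this subset of $B$ has measure $\gtrsim\ell$. Thus
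\[
J^s\ell^{1/r}\lesssim J^\sigma+J^{k-\eta}\ell^{k+N}.
\]
The choice $\ell^{N+k}=J^{-\nu}$ yields $s\le\sigma+\nu\theta_3$.

(iv) \emph{Concentration.} Let $W$ be a Schwartz function with $W(0)=1$ and spectrum in $|\xi|\le1/2$. For $1/J\le\tau\le1$, take $f=e^{iJx_1}W(x/\tau)\phi(v)$, and let $g$ be an $N$-fold primitive in $v$ of $\op f$. Then
\[
J^s\tau^{d/r}\lesssim J^\sigma\tau^{d/p}+J^{k-\eta}\tau^{d/q}.
\]
If $d(1/q-1/p)\ge\nu$, we may choose $\tau^{d(1/q-1/p)}=J^{-\nu}$. This yields $s\le\sigma+\nu\theta_4$.
\end{proof}

\begin{cor}
Let $m\ge1$ be an integer, $k\in\{1,2\}$ and $(\alpha,\beta)=(\frac1{km},k)$. For any exponents as in \eqref{range}, there is an operator \eqref{td} satisfying \eqref{nd} for which averaging lemma \ref{B} fails at every $s>\sigma+\nu\theta_*(1/\alpha,1/\alpha)$.
\end{cor}

\begin{proof}
Let $\op_0$ be the operator of order $k$ in averaging lemma \ref{C}, with $\ba=(1,v,\dots,v^m)$. Here $d-1=m$, and \eqref{nd} holds with the given $\alpha,\beta$. Take $\op=\op_0-\Delta_{x'}$, with additional variables $x'\in\R^{d'}$. Since $|\op|\ge\max(|\op_0|,|\xi'|^2)$, condition \eqref{nd} persists.

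Examples (i)--(iii) remain solutions, independent of $x'$. If $q<p$, use (iv) in all $d+d'$ variables. For large $d'$ the chosen $\tau$ is at least $J^{-1/2}$, so the bound for $g$ is unchanged.
\end{proof}

\begin{rem}
Condition \eqref{condA} is sharp as well. The building block exists for any homogeneous symbol with $n=1$. Multiply examples (i) and (iii) by $W(x/R)$ and let $R\to\infty$. The commutator is $O(1/R)$ and can be absorbed into $g$, and the powers of $R$ in \eqref{multi} cancel.

Letting $\ell\to0$ with $J$ fixed, example (i) shows that \eqref{multi} requires $\theta(N+1/\alpha)\le1/r'$. This holds for \emph{every} homogeneous symbol with a zero of order $1/\alpha$, and it is the only active condition when $p,q\le2$. For $(\partial_1+v\partial_2)^k$, where $\alpha=1/k$, example (iii) shows that $\theta(N+1/\alpha)\le1/r$ is required too.
\end{rem}

\subsection{The truncation property cannot be dropped}

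Consider the second order operator
\[
\op=\partial_t-iv\Delta_x-\partial_y^2,\qquad(t,x,y)\in\R\times\R^{d-2}\times\R,\quad v\in(\tfrac12,2),
\]
with symbol $i(\tau+v|\xi|^2)+\zeta^2$. If the symbol is at most $\delta\ll J$ in modulus at a frequency of size $J$, then $|\xi|^2\gtrsim J$. So \eqref{nd} holds with $\alpha=\beta=1$. For $N=0$ and $1<p=q<2$, inequality \eqref{multi} would give
\begin{equation}\label{false}
\|\of_J\|_p\lesssim J^{-s}\big(\|f_J\|_p+\|g_J\|_p\big)
\end{equation}
for all $s<1/p'$. In fact the gain tends to zero as $d\to\infty$.

\begin{prop}
Let $\phi=1$ near $v=1$, let $1<p<2$, and put $\kappa=(d-2)(\frac1p-\frac12)+\frac1p$. Then \eqref{false} forces $s\le1/(\kappa p')$.
\end{prop}

\begin{proof}
Let $G_0(t)$, $G_1(x)$, $G_2(y)$ be non-zero Schwartz functions with compact spectra not containing the origin. Arrange that $\widehat G_0(-v|\xi|^2)=1$ for $v\in(\frac12,2)$ and $\xi\in\operatorname{supp}\widehat G_1$. For small $\ell$, put $G=G_1(x)G_2(\ell^{1/2}y)$ and $S_v(t)=e^{t(iv\Delta_x+\partial_y^2)}$, and set
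\[
g=G_0(t)\,G\,\mathbf 1_{(1,1+c\ell)}(v),\qquad f(t)=\int_0^\infty S_v(t')g(t-t')\,dt' .
\]
Then $\op f=g$, and $\|g\|_p\sim\ell^{1/(2p)}$. The standard bounds for the Schr\"odinger and heat flows of such data give
\[
\|S_v(t)G\|_u\lesssim(1+t)^{(d-2)(1/u-1/2)}e^{-c'\ell t}\ell^{-1/(2u)},\qquad1\le u\le\infty .
\]
By Young's inequality in $t$, $\|f\|_p\lesssim\ell^{-\kappa}\|g\|_p$.

Now let $1/\ell\le t\le2/\ell$. The same bound gives $\|\of(t)\|_\infty\lesssim\ell^{d/2}$. The Fourier transform of $f(t)$ in $(x,y)$ is
\[
e^{-t(iv|\xi|^2+\zeta^2)}\big(1+O(\ell)\big)\widehat G,\qquad1<v<1+c\ell .
\]
The phase varies by $O(c)$ in $v$, so $\|\of(t)\|_2\gtrsim\ell^{3/4}$ if $c$ is small. Use $\|\cdot\|_2^2\le\|\cdot\|_p^p\|\cdot\|_\infty^{2-p}$ and integrate in $t$. This gives $\|\of\|_p\gtrsim\ell^{1/p'-\kappa}\|g\|_p$.

Finally, replace $f$ by $f(Jt,J^{1/2}x,J^{1/2}y,v)$, with $J=\ell^{-\kappa}$. This moves the spectrum to frequencies of size $J$, and multiplies $g$ by $J$ relative to $f$. So \eqref{false} gives $\ell^{1/p'}\lesssim\ell^{\kappa s}$.
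\end{proof}

\section{Quasilinear equations}\label{s:nl}

We end with the class of equations considered in \cite{TT},
\[
\sum_j\partial_{x_j}A_j(\rho)-\sum_{j,l}\partial^2_{x_jx_l}B_{jl}(\rho)=S(\rho)\qquad\text{in }\mathcal O,
\]
with smooth $\ba=A'$ and $\bb=B'\ge0$. Let $\chi_\rho(v)=\mathbf 1_{v<\rho}-\mathbf 1_{v<0}$. The kinetic formulation has the form
\begin{equation}\label{kin}
\op(\nabla_x,v)\chi_\rho=\partial_vg+g_0,
\end{equation}
where $\op$ is given by \eqref{td}, and $g,g_0$ are measures on $\mathcal O\times I$ which are finite locally in $x$.

\begin{cor}
Let $\rho$ take values in a compact subset of $I$ and satisfy \eqref{kin}. If \eqref{nd} holds with $\alpha\le1$ and $\alpha\beta\le1$, then
\[
\rho\in H^s_{loc}(\mathcal O)\qquad\text{for all }s<\frac{\alpha\beta}{2\alpha+1}.
\]
\end{cor}

\begin{proof}
Absorb $g_0$ into $g$ by taking a primitive in $v$. Let $f=\chi_\rho$, and let $\phi=1$ on an interval containing the range of $\rho$. Then $\of-\rho$ is constant. Apply averaging lemma \ref{B} with $N=q=1$, $\eta=0$, $r=2$ and $p=\alpha+2$. For these values $\theta_*=\alpha/(2\alpha+2)$.

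Suppose that $\rho\in H^s_{loc}$ for all $s<s_j$, where $0\le s_j<\alpha\beta/(2\alpha+1)$. This is true for $s_0=0$. Since
\[
\int|\chi_{\rho(x)}-\chi_{\rho(x')}|^p\,dv=|\rho(x)-\rho(x')|,
\]
we may take $\sigma=0$ or any $0<\sigma<s_j/p$ in \eqref{data}. The averaging lemma then improves $s_j$ to
\[
s_{j+1}=(1-\theta_*)\frac{s_j}p+\theta_*\beta=\frac{s_j+\alpha\beta}{2\alpha+2}.
\]
This sequence increases to $\alpha\beta/(2\alpha+1)$.
\end{proof}

For conservation laws and degenerate diffusion, \cite{TT} obtained this order in $W^{s,1}_{loc}$ under \eqref{link} with $\mu=1-\alpha$. For degenerate elliptic equations with $\alpha<1/2$, the order $2\alpha/(2\alpha+1)$ exceeds the order $\alpha$ found there. The sign of the entropy production has not been used, and we do not claim that the corollary is optimal. In special cases the sign is known to give more \cite{GL,Ge}.

\end{document}
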